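\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\ox}{\otimes}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\proj}[1]{|#1\rangle\langle#1|}
\newcommand{\hrow}{h_{\mathrm{row}}}
\newcommand{\hcol}{h_{\mathrm{col}}}
\DeclareMathOperator{\spn}{span}

\title{Undecidability of the Spectral Gap\\ for Six-Level Spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

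\begin{document}
\maketitle

\begin{abstract}
We show that no algorithm can decide whether a translationally invariant,
nearest-neighbour chain of six-level spins with rational interactions is gapped
or gapless. Earlier undecidability theorems, in one or two dimensions, need a
local dimension large enough to hold a universal Turing machine and a quantum
phase estimation routine. Each of our instances has either a unique ground state
with a gap that does not close with the length, or a spectrum that becomes dense
above the ground state energy. With seven levels on the square lattice, or
thirteen on the chain, we can arrange in addition that the gap in the gapped case
is at least the interaction strength, and that the Hamiltonian is an arbitrarily
small perturbation of a fixed classical one. The proof uses neither tilings nor
phase estimation. It encodes the halting problem in products of two rational
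$3\times3$ matrices, and lets one particle evaluate such a product by hopping
through a conserved binary word.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Definitions and notation}

We work in the setting of Cubitt, Perez-Garcia and Wolf~\cite{CPW}, with open
boundary conditions throughout. Every site carries the space $\C^d$. On a chain of
$L\ge2$ sites, a Hermitian two-site term $h$ and a Hermitian on-site term $h_1$
define
\[
  H^L=\sum_{i=1}^{L-1}h^{(i,i+1)}+\sum_{i=1}^{L}h_1^{(i)} .
\]
On the $L\times L$ square lattice, $H^L$ is the sum of a term $\hrow$ on every
horizontal bond, a term $\hcol$ on every vertical bond and a term $h_1$ on every
site. We refer to the list of local terms as the \emph{interaction}. Its
\emph{strength} is the largest of their operator norms, and it is \emph{classical}
if they are all diagonal in the standard basis.

We write $\lambda_0\le\lambda_1\le\cdots$ for the eigenvalues of $H^L$, repeated
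according to multiplicity. The \emph{ground state energy density} $E_\rho$ is the
limit of $\lambda_0$ divided by the number of sites. The following two notions are
those of~\cite{CPW}.

\begin{definition}[Gapped]
The family $\{H^L\}$ is \emph{gapped} if there is $\gamma>0$ such that
$\lambda_1-\lambda_0\ge\gamma$ for all sufficiently large $L$. In particular, the
ground state is then unique.
\end{definition}

\begin{definition}[Gapless]
The family $\{H^L\}$ is \emph{gapless} if there is $c_0>0$ such that the largest
distance from a point of $[\lambda_0,\lambda_0+c_0]$ to the spectrum of $H^L$ tends
to zero as $L\to\infty$.
\end{definition}

For a subspace $U$ we denote by $\Pi_U$ the orthogonal projector onto $U$, and by
$A_U$ the orthogonal projector onto the antisymmetric part of $U\ox U$. Operators
defined on a subspace are extended by zero. We let $\N=\{0,1,2,\dots\}$ and fix a
universal Turing machine UTM.

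\subsection{Main results}

\begin{theorem}[Main theorem]\label{thm:main}
Let $d=6$. There is an algorithm which, given $n\in\N$, outputs an interaction
$h(n),h_1(n)$ with rational entries and strength at most $1$, such that on the
chain:
\begin{enumerate}
\item if UTM halts on input $n$, then $\{H^L(n)\}$ is gapped;
\item if UTM does not halt on input $n$, then $\{H^L(n)\}$ is gapless.
\end{enumerate}
The same holds on the square lattice with $\hrow=h(n)$ and $\hcol=0$.
\end{theorem}

The size of the gap in Theorem~\ref{thm:main} depends on $n$. A few more levels
remove this dependence.

\begin{theorem}[Uniform gap]\label{thm:uniform}
Take $d=7$ on the square lattice, or $d=13$ on the chain. There are a fixed
classical interaction $I_{\mathrm{cl}}$ and an algorithm which, given $n\in\N$,
outputs an interaction $I(n)$, both with rational entries, such that for every
rational $0<\beta\le1/12$ the interaction $I_{\mathrm{cl}}+\beta I(n)$ has the
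following properties.
\begin{enumerate}
\item Its strength is at most $1$, and that of $I(n)$ is at most $6$.
\item If UTM does not halt on input $n$, then for every $L$ the ground state is a
  standard basis state and $\lambda_1-\lambda_0\ge1$.
\item If UTM halts on input $n$, then $\{H^L(n)\}$ is gapless.
\end{enumerate}
\end{theorem}

\noindent We add a few remarks.
\begin{itemize}
\item Since halting is undecidable, so is the spectral gap problem for
  spin-$\tfrac52$ chains, even under the promise that the system is gapped or
  gapless. The same follows for every $d\ge6$ (Section~\ref{sec:six}), and on every
  higher-dimensional cubic lattice by taking uncoupled chains.
\item Theorem~\ref{thm:uniform} keeps the quantitative features of the main theorem
  of~\cite{CPW}: a gap at least as large as the interaction strength, and an
  arbitrarily small distance from a classical model. Halting corresponds there to
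  the gapless case, as in~\cite{BCLP}, whereas Theorem~\ref{thm:main} follows the
  convention of~\cite{CPW}.
\item All the interactions are real, and are written out in
  Sections~\ref{sec:hamiltonian} and~\ref{sec:together}. They depend on $n$ only
  through four rational numbers.
\item We do not settle the cases $2\le d\le5$, and we make no claim about periodic
  boundary conditions.
\end{itemize}

\begin{corollary}[Axiomatic independence]
Consider a recursively axiomatised formal system which can express that a rational
interaction is gapped, and which proves no false statement of this form or its
negation. Then there is a rational interaction on a chain of six-level spins for
which the system proves neither that it is gapped nor that it is not.
\end{corollary}

Indeed, otherwise a search through all proofs would decide the halting problem. On
the way to Theorem~\ref{thm:main} we also obtain the following.

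\begin{theorem}[Undecidability of the ground state energy density]\label{thm:density}
Let $d=6$. There is an algorithm which, given $n\in\N$, outputs a rational
interaction on the chain, of strength at most $1$, such that $E_\rho<0$ if UTM halts
on input $n$ and $E_\rho=0$ otherwise.
\end{theorem}

\subsection{Relation to physics and to earlier work}

The spectral gap problem was proved undecidable at a fixed local dimension
in~\cite{CPW} for the square lattice, and by Bausch, Cubitt, Lucia and Perez-Garcia
for chains~\cite{BCLP}. These constructions have since been extended to phase
diagrams~\cite{BCW}, to rotationally symmetric interactions~\cite{CL} and to the
bulk gap of the infinite chain~\cite{Xu}. In all of them the input is stored in a
phase, extracted by quantum phase estimation and passed to a universal Turing
machine. Each site must hold the states and symbols of these machines and of a
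clock. The resulting $d$ is very large, and as far as we know no numerical value
has been published for it.

This left open whether undecidability is confined to spins far larger than those
of ordinary magnetic models. For qubit chains that are frustration-free, Bravyi and
Gosset classified the gapped and gapless cases~\cite{BG}. In the other direction,
there are individual models with $d\le10$ whose behaviour changes abruptly at a very
large size~\cite{size}, and estimating the ground state energy of a finite
translationally invariant chain is $\mathrm{QMA}_{\mathrm{EXP}}$-complete for $d$
around $40$~\cite{BCO}. Neither result gives undecidability at a fixed $d$.
Theorem~\ref{thm:main} shows that six levels suffice. Our interactions are finely
tuned, and we claim no stability under perturbations; the construction
of~\cite{BCLP} is known to be unstable~\cite{CL2}.

Several of our ingredients come from this literature. Cutting the chain into
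segments by markers, so that a halting computation earns a tiny negative energy per
segment, is the strategy of~\cite{BCLP}. The competition between a trivial gapped
sector and a sector tensored with a gapless model, which we use for
Theorem~\ref{thm:uniform}, is from~\cite{CPW}. Producing boundary terms by cancelling
one-site against two-site terms is due to Gottesman and Irani~\cite{GI}. Our hopping
term is a Feynman--Kitaev propagation term~\cite{KSV} with non-unitary matrices; see
\cite{UHB} for non-unitary history states, and~\cite{NW,BCO} for computations driven
by exchanging neighbouring spins.

Comparing two digit strings by means of triangular $3\times3$ matrices goes back to
Paterson~\cite{Paterson}. Undecidable problems about matrix products of fixed
dimension have been applied to probabilistic automata~\cite{BC} and to matrix
product operators~\cite{KGE}. For us, every generator and every matrix dimension
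costs one level of the spin, so both numbers must be small. The results we know
need more of one or the other. Examples are five $3\times3$ or two $9\times9$
matrices for the vanishing of an entry~\cite{CHHN}, the Post correspondence problem
with five~\cite{Neary} or four~\cite{PCP4} pairs, and $5799$ matrices of size
$2\times2$ for mortality~\cite{QSDL}. We therefore give a direct reduction to an
inequality for two $3\times3$ matrices. It borrows one idea from Neary~\cite{Neary}:
a choice may be left free when it is made, provided that a wrong choice produces
output which cannot be read back later.

\subsection{Brief overview of the proof}

\noindent\textbf{Step 1: encode halting in two matrices.}
In Section~\ref{sec:matrices} we compute from $n$ two contractions $M_0,M_1$ on
$\C^3$, a vector $v$ and two row vectors $f,g$. Some product $M_w$ of the two
matrices satisfies $|fM_wv|<|gM_wv|$ if and only if UTM halts on $n$.

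\medskip\noindent\textbf{Step 2: let a particle evaluate the product.}
The six states of a site are two letters, three internal states of a mobile particle
and a marker. When the particle hops over the letter $b$, its internal state is
multiplied by $M_b$. At a marker it pays a penalty given by $f$ and receives a bonus
given by $g$. The bonus can be exponentially small, so one might fear that the
particle could earn it by cheating slightly along the way.
Section~\ref{sec:hamiltonian} shows that contractivity rules this out. Negative
energy is therefore available precisely when UTM halts.

\medskip\noindent\textbf{Step 3: from negative energy to the spectral gap.}
In Section~\ref{sec:together} we first allow only one segment. If its energy can be
negative, it gives an isolated ground state. If not, a ferromagnetic band starts at
the ground state energy. We then allow many segments and make them compete with a
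classical vacuum, which gives the uniform gap.

\section{Computing with two \texorpdfstring{$3\times3$}{3x3} matrices}
\label{sec:matrices}

Let $W=\C^3$, with standard basis $e_1,e_2,e_3$, and let $V=\spn(e_1,e_3)$. For a
binary word $w=w_0\cdots w_{T-1}$, possibly empty, put
$M_w=M_{w_{T-1}}\cdots M_{w_0}$. This section proves the following.

\begin{theorem}[Two-matrix encoding]\label{thm:matrices}
From $n$ one can compute rational $3\times3$ matrices $M_0,M_1$, a rational column
vector $v$ and rational row vectors $f,g$ for which there is a set of
\emph{accepted} words with the following properties.
\begin{enumerate}
\item\label{it:norms} $\|M_0\|,\|M_1\|\le\frac12$, $\|f\|\le1$, $\|g\|\le\frac18$,
  and $v=(a,1,1)^{\mathsf T}$ with $\|v\|\le2$.
\item\label{it:V} $V$ is invariant under $M_0$ and $M_1$, and $g$ vanishes on $V$.
\item\label{it:test} If $w$ is accepted, then $gM_wv\ne0$ and
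  $|fM_wv|\le\frac1{10}|gM_wv|$. Otherwise $|fM_wv|\ge|gM_wv|$.
\item\label{it:halt} If UTM does not halt on $n$, no word is accepted. If it halts,
  there is an accepted word $w^*$ such that every other accepted word $w$ is longer
  and satisfies $|gM_wv|\le\frac1{36}|gM_{w^*}v|$.
\end{enumerate}
\end{theorem}

The idea is to read a word in two ways at once. The set of positions of its ones
generates a sequence of digits, many for each position, which check and copy that
set. The parities of the same positions form a second sequence, with only one digit
for each one. We demand that the two sequences agree. The later part of the word is
then forced to read back the earlier part, which is how a queue works.

\subsection{Queue machine and controller}

A \emph{queue machine} has finitely many states, one of which is halting, and a
first-in, first-out queue with prescribed initial contents. In each step it removes
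the first letter of the queue. Depending on that letter and on its state, it enters
a new state and appends a possibly empty word to the queue. If the queue is empty,
it waits forever. Such a machine can simulate a Turing machine by cycling the tape
contents through the queue~\cite{Kozen}. So we can compute from $n$ a queue machine,
with non-halting initial state, that halts if and only if UTM halts on $n$.

Adding an unused letter if necessary, identify its letters with the non-zero
elements of $\Z_m$, where $m$ is odd. Choose $N\ge13$ such that the initial queue and
all words that can be appended have length at most $N$.

The \emph{controller} is a deterministic finite automaton that reads one bit and
emits one element of $\Z_m$ at each time $k=0,1,2,\dots$. Its state consists of the
\emph{phase} $k\bmod Nm$, a state of the queue machine, a buffer of at most $N$
letters and a register with values in $\Z_{2m}$. Initially the queue machine is in
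its initial state, the buffer holds the initial queue and the register holds $-1$.
On reading the bit $\theta$ at time $k$, the controller does two things.
\begin{enumerate}
\item If $\theta=1$ and $k=Nt$ with $t\not\equiv0\pmod m$, it performs one step of
  the queue machine as if the letter $t\bmod m$ had been removed from the queue. It
  replaces the buffer by the word which that step appends.
\item It removes the first letter $\gamma$ from the buffer and emits it, taking
  $\gamma=0$ if the buffer is empty. It sets the register to the residue congruent
  to $\theta$ modulo $2$ and to $\gamma$ modulo $m$.
\end{enumerate}

A \emph{move} is a pair consisting of a bit and a controller state in which the queue
machine has not halted. It is \emph{halting} if it makes the queue machine halt. A
move \emph{follows} another if it starts in the state in which the other ends, so
nothing follows a halting move. We add two auxiliary, non-halting moves $\tau_{-2}$
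and $\tau_{-1}$, of phases $-2$ and $-1$. We declare that $\tau_{-1}$ follows
$\tau_{-2}$ and that the two moves out of the initial state follow $\tau_{-1}$; no
other relation involves them. A \emph{path} is a sequence of moves, each following
the one before. Along a path the phase increases by one at each move.

Go through the moves in any order and assign them positive integers $u(\tau)$, each
more than three times the previous one. For non-auxiliary moves, choose $u(\tau)$
congruent modulo $2m$ to the change of the register under $\tau$. Let $K$ be a
multiple of $2m$ larger than $3\max u$, and call $s(\tau)=K+u(\tau)$ the
\emph{stride} of $\tau$. The growth of $u$ implies:
\begin{equation}\label{eq:unique}
  \text{for $j\le3$, a multiset of $j$ moves is determined by its total stride.}
\end{equation}
To see this, cancel the common elements of two such multisets and consider the
largest remaining value of $u$.

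For $j=1,2,3$ let $G_j$ be the set of total strides of paths of $j$ moves, and let
$G_*\subseteq G_1$ be the set of strides of halting moves. Note that
\begin{equation}\label{eq:ranges}
  G_j\subset\bigl(jK,(j+1)K\bigr).
\end{equation}
Finally put $p_{-1}=-1$, $p_{-2}=p_{-1}-s(\tau_{-1})$ and
$p_{-3}=p_{-2}-s(\tau_{-2})$.

\begin{definition}[Path set]
A finite set $P=\{p_0<p_1<\cdots\}\subset\N$, possibly empty, is a \emph{path set} if
there is a path $\tau_{-2},\tau_{-1},\tau_0,\tau_1,\dots$ with
$p_k-p_{k-1}=s(\tau_k)$ for every element $p_k$.
\end{definition}

The moves are determined by the path set, and $p_k>k$ for all $k\ge0$. Moreover
$p_k\bmod2m$ is the content of the register after $\tau_k$. Hence
\begin{equation}\label{eq:residues}
  p_k\bmod2=\text{the bit read by }\tau_k,\qquad
  p_k\bmod m=\text{the element emitted by }\tau_k .
\end{equation}

\subsection{Digit tracks}

Let $P\subseteq\N$ be any set. For $t\in\N$ let $\chi(t)=1$ if $t\in P$ and
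$\chi(t)=0$ otherwise. For a finite set $G\subset\N$ let
\[
  \nu_G(t)=\bigl|\{p\in P\cup\{p_{-1},p_{-2},p_{-3}\}:\ t-p\in G\}\bigr| .
\]
The \emph{digits} $\theta_k=\theta_k(P)$, $k\in\N$, are the integers
\begin{equation}\label{eq:digits}
\begin{aligned}
  \theta_{Nt}&=\chi(t), &&\text{(copy)}\\
  \theta_{Nt+2}&=\nu_{\{0,\dots,K\}}(t), &&\text{(spacing)}\\
  \theta_{Nt+2+2j}&=\nu_{G_j}(t)-\chi(t),\quad j=1,2,3, &&\text{(predecessors)}\\
  \theta_{Nt+10}=\theta_{Nt+11}&=\nu_{G_*}(t)+\chi(t), &&\text{(halting)}
\end{aligned}
\end{equation}
and all other digits are zero. We shall use three properties that can be read off
from this definition. First, $|\theta_k|\le K+1$. Second, the digits are
\emph{causal}: $\theta_k(P)$ depends only on $P\cap[0,k/N]$. Third, since $N\ge13$,
two consecutive digits can both be non-zero only at positions $Nt+10$ and $Nt+11$,
where they are non-negative.

\begin{lemma}[Digits check paths]\label{lem:check}\leavevmode
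\begin{enumerate}
\item\label{it:complete} All digits of a path set $P$ are $0$ or $1$, with one
  exception: if its last move is halting, then $\theta_{Nt+10}=\theta_{Nt+11}=2$ for
  $t=\max P$.
\item\label{it:sound} If $P\subseteq\N$ has $\theta_k(P)\in\{0,1\}$ for all
  $k\le Nt+8$, then $P\cap[0,t]$ is a path set.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{it:complete}) The points $p_{-3},p_{-2},p_{-1},p_0,\dots$ are more than $K$
apart. By~\eqref{eq:ranges}, each function $\nu$ in~\eqref{eq:digits} therefore takes
values in $\{0,1\}$. At $t=p_k$ we have $\nu_{G_j}(t)=1$, because
$p_k-p_{k-j}\in G_j$. So the predecessor digits are also $0$ or $1$. A halting digit
equals $2$ exactly when $t=p_k$ and $p_k-p_{k-1}\in G_*$, that is, when $\tau_k$ is
halting. Such a move must be the last.

(\ref{it:sound}) Suppose that $\{p_0,\dots,p_{k-1}\}$ is a path set, where $k\ge0$,
and that the next element of $P$ is $p_k\le t$. The spacing digit at $p_k$ is at most
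$1$, so $p_k-p_{k-1}>K$. The predecessor digits at $p_k$ are non-negative, so for each
$j=1,2,3$ some earlier point lies at a distance in $G_j$ from $p_k$.

For $j=1$ this point can only be $p_{k-1}$, by~\eqref{eq:ranges}. Thus
$p_k-p_{k-1}=s(\tau)$ for some move $\tau$. It follows that $p_k-p_{k-i}$ lies in
$(iK,(i+1)K)$ for $i\le3$ and exceeds $4K$ for $i>3$. So for $j=2,3$ the point in
question is $p_{k-j}$. By~\eqref{eq:unique}, each of the multisets
$\{\tau_{k-1},\tau\}$ and $\{\tau_{k-2},\tau_{k-1},\tau\}$ can be arranged into a
path.

If $\tau_{k-1}$ followed $\tau$, then $\tau$ and $\tau_{k-2}$ would have the same
phase. This is impossible for two entries of a path of three moves. Hence $\tau$
follows $\tau_{k-1}$, and $\{p_0,\dots,p_k\}$ is a path set.
\end{proof}

We now feed the controller with the digits of its own path. Suppose that moves
$\tau_0^*,\dots,\tau_{k-1}^*$ have been made, none of them halting, and let
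$P_k^*=\{p_0^*,\dots,p_{k-1}^*\}$ be their path set. By Lemma~\ref{lem:check},
$\theta_k(P_k^*)$ is a bit. Let $\tau_k^*$ be the move that the controller makes on
reading it. We stop after a halting move, and denote by $P^*$ the finite or infinite
set of all $p_k^*$. Since $p_k^*>k$, causality shows that the bit read at time $k$
is $\theta_k(P^*)$.

\begin{lemma}[Simulation]\label{lem:simulation}
$P^*$ is finite if and only if UTM halts on input $n$.
\end{lemma}

\begin{proof}
The bit read at time $Nt$ is $1$ exactly when $t=p_i^*$ for some $i$. In that case
$i<Nt$, and by~\eqref{eq:residues} the residue $t\bmod m$ is the element emitted at
time $i$. So the letters on which the controller runs the queue machine are its own
non-zero emissions, in order, and each is used eventually unless the machine halts
first.

The buffer is replaced only at positive multiples of $N$, by which time its previous
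contents have been emitted. The non-zero emissions are therefore the letters of the
initial queue, followed by those of the appended words. By induction on the number
of steps, the controller performs exactly the computation of the queue machine.
\end{proof}

\subsection{Accepted words}

Let $w$ be a binary word of length $T$ whose ones are at the positions
$P=\{p_0<\dots<p_{r-1}\}$. We call $w$ \emph{accepted} if
\begin{equation}\label{eq:accept}
  \theta_k(P)=p_k\bmod2\quad\text{for all }k<r,\qquad
  \theta_r(P)=\theta_{r+1}(P)=2,\qquad T\text{ is even}.
\end{equation}

\begin{lemma}[Acceptance and halting]\label{lem:accept}
An accepted word exists if and only if UTM halts on $n$. In that case all accepted
words have the same number of ones, and one of them, $w^*$, is shorter than all the
others by at least $2$.
\end{lemma}

\begin{proof}
Let $w$ be accepted. Two consecutive digits are non-zero, so $r=Nt+10$ for some $t$.
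By Lemma~\ref{lem:check}(\ref{it:sound}), $P'=P\cap[0,t]$ is a path set. It has the
same digits as $P$ up to position $r+1$. By
Lemma~\ref{lem:check}(\ref{it:complete}), its last move is halting and
$t=\max P'$.

We claim that $P'=P^*$. Suppose that $p_k\in P'$ and that the first $k$ moves of $P'$
are $\tau_0^*,\dots,\tau_{k-1}^*$. By~\eqref{eq:residues} and~\eqref{eq:accept}, the
next move reads the bit $\theta_k(P)$. Since $p_k>k$, causality gives
$\theta_k(P)=\theta_k(P_k^*)$, so this move is $\tau_k^*$. The claim follows by
induction, and UTM halts by Lemma~\ref{lem:simulation}.

Conversely, suppose that $P^*$ is finite, and put $t^*=\max P^*$ and
$r^*=Nt^*+10>|P^*|$. We have just seen that an accepted word has $r^*$ ones and
satisfies $P\cap[0,t^*]=P^*$. Any set $P$ with this last property has the same digits
as $P^*$ up to position $r^*+1$. These are bits below position $r^*$, followed by two
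digits $2$. Also $\theta_k(P^*)=p_k^*\bmod2$ for $k<|P^*|$. Hence the accepted words
are exactly the words of even length with $r^*$ ones, of which the first $|P^*|$ are
at $P^*$ and the others satisfy $p_k\equiv\theta_k(P^*)\pmod2$.

Obtain $w^*$ by taking each of these remaining $p_k$ in turn as small as possible,
and then taking the least even length that accommodates them. The increments
$p_k-p_{k-1}$ have prescribed parities, so any other choice of positions increases
$p_{r^*-1}$ by at least $2$. Any other choice of length also adds at least $2$.
\end{proof}

\subsection{The matrices}

\begin{proof}[Proof of Theorem~\ref{thm:matrices}]
Put $C=2K+6$ and $x=1/(20C+1)$, so that $Cx/(1-x)=1/20$ and $x<1/100$. Every element
$p\in P$ contributes the same pattern to the digits~\eqref{eq:digits}, shifted by
$Np$. For finite $P$ we thus have
\begin{equation}\label{eq:series}
  \sum_{k\ge0}\bigl(1-2\theta_k(P)\bigr)x^k=a+c\sum_{p\in P}x^{Np},
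\end{equation}
where $a=\sum_{k\ge0}(1-2\theta_k(\emptyset))x^k$ and
\[
  c=-2\Biggl[1+x^2\sum_{l=0}^Kx^{Nl}
    +\sum_{j=1}^3x^{2+2j}\Bigl(\sum_{l\in G_j}x^{Nl}-1\Bigr)
    +(x^{10}+x^{11})\Bigl(\sum_{l\in G_*}x^{Nl}+1\Bigr)\Biggr].
\]
The empty set is a path set, so its digits are bits, and only finitely many of them
are non-zero. Hence $a$ and $c$ are computable rational numbers, with
$|a|\le1/(1-x)$ and $|c|\le2/(1-x)$. Define
\begin{gather*}
  M_0=\frac16\begin{pmatrix}1&0&0\\0&-1&0\\0&0&x^N\end{pmatrix},\qquad
  M_1=\frac16\begin{pmatrix}1&-1&c\\0&-x&0\\0&0&x^N\end{pmatrix},\qquad
  v=\begin{pmatrix}a\\1\\1\end{pmatrix},\\
  f=\tfrac14\,(1,\ 3+3x,\ 0),\qquad g=\tfrac18\,(0,\ x,\ 0).
\end{gather*}
Part~(\ref{it:V}) is immediate. Part~(\ref{it:norms}) follows by bounding operator
norms by Frobenius norms.

For a word $w$ of length $T$ with ones at $p_0<\dots<p_{r-1}$, induction on $T$ gives
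\[
  6^TM_wv=\Bigl(a+c\sum_{k<r}x^{Np_k}-\sum_{k<r}(-1)^{p_k}x^k,\ \
  (-1)^Tx^r,\ \ x^{NT}\Bigr)^{\mathsf T}.
\]
Together with~\eqref{eq:series}, this yields
\begin{equation}\label{eq:values}
  |gM_wv|=\frac{x^{r+1}}{8\cdot6^T},\qquad
  fM_wv=\frac1{4\cdot6^T}\sum_{k\ge0}F_kx^k,
\end{equation}
where the $F_k$ are the integers
\[
  F_k=1-2\theta_k(P)+
  \begin{cases}
    -(-1)^{p_k}&k<r,\\
    3(-1)^T&k\in\{r,r+1\},\\
    0&k>r+1 .
  \end{cases}
\]
All of them satisfy $|F_k|\le C$.

We claim that $F_0=\dots=F_{r+1}=0$ if and only if $w$ is accepted. For $k<r$, the
equation $F_k=0$ says that $\theta_k=p_k\bmod2$. The equations $F_r=F_{r+1}=0$ say
that $\theta_r=\theta_{r+1}=2$ if $T$ is even, and that $\theta_r=\theta_{r+1}=-1$ if
$T$ is odd. The latter cannot happen, as two consecutive digits are never both
negative. This proves the claim.

If $w$ is accepted, then $|\sum_kF_kx^k|\le Cx^{r+2}/(1-x)=x^{r+1}/20$. Otherwise the
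first non-zero coefficient has index $j\le r+1$, and
$|\sum_kF_kx^k|\ge\frac{19}{20}x^j\ge\frac{19}{20}x^{r+1}$. Comparing
with~\eqref{eq:values} gives part~(\ref{it:test}). Part~(\ref{it:halt}) follows from
Lemma~\ref{lem:accept} and the first equation in~\eqref{eq:values}.
\end{proof}

\section{Encoding matrix products in local Hamiltonians}
\label{sec:hamiltonian}

From now on we use only the statement of Theorem~\ref{thm:matrices}. We write
$\hat v=v/\|v\|$.

\subsection{Local terms}

The space at each site is
\[
  \C^6=\spn(\ket0,\ket1)\oplus W\oplus\spn(\ket\#).
\]
A site in the three summands holds a \emph{letter}, a \emph{walker} or a
\emph{marker}, respectively. For $b\in\{0,1\}$ let $D_b:\C^6\ox\C^6\to W$ be the map
\[
  D_b=\bra b\ox\Pi_W-(M_b\Pi_W)\ox\bra b .
\]
It sends $\psi\ox\ket b+\ket b\ox\psi'$ to $\psi'-M_b\psi$, for $\psi,\psi'\in W$.
Define
\begin{align*}
  S&=\Pi_W-\proj{\hat v}, &&\text{(start penalty)}\\
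  h_{\mathrm{hop}}&=D_0^\dagger D_0+D_1^\dagger D_1, &&\text{(hopping)}\\
  h_{\mathrm{pair}}&=\Pi_W\ox\proj{e_2}, &&\text{(adjacent walkers)}\\
  h_{\mathrm{test}}&=\bigl(f^\dagger f-\tfrac18g^\dagger g\bigr)\ox\proj\#,
    &&\text{(test at a marker)}
\end{align*}
and let
\begin{equation}\label{eq:H0}
  h_0=h_{\mathrm{hop}}+h_{\mathrm{pair}}+h_{\mathrm{test}}-(\id-\proj\#)\ox S,
  \qquad
  H_0^L=\sum_{i=1}^{L-1}h_0^{(i,i+1)}+\sum_{i=1}^LS^{(i)} .
\end{equation}
All entries are rational. The maps $D_0$ and $D_1$ have orthogonal supports, so
$\|h_{\mathrm{hop}}\|\le5/4$ and $\|h_0\|\le17/4$.

The positions of the markers are conserved by $H_0^L$. Fix them, and call a maximal
interval without markers a \emph{block}. A block is \emph{closed} if a marker follows
it. The last term of $h_0$ cancels $S$ everywhere except on the first site of each
block. Thus $H_0^L$ is a sum of \emph{block operators} acting on disjoint sets of
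sites. Each consists of $S$ on the first site, the terms
$h_{\mathrm{hop}}+h_{\mathrm{pair}}$ on the internal bonds and, if the block is closed,
$f^\dagger f-\frac18g^\dagger g$ on the last site. A block operator conserves the
number of walkers and the word obtained by reading the letters from left to right.

The rest of this section proves the following.

\begin{theorem}[Block spectrum]\label{thm:blocks}
If UTM does not halt on $n$, every block operator is positive semidefinite. If it
halts, let $\ell=|w^*|+2$. Then there is $0<\delta\le1/256$ such that:
\begin{enumerate}
\item the operator of a closed block of length $\ell-1$ has a simple eigenvalue
  $-\delta$, whose unit eigenvector $\Omega$ has one walker and the word $w^*$;
\item every other eigenvalue of every block operator is at least $-\delta/2$;
\item the operators of blocks that are shorter than $\ell-1$, or not closed, are
  positive semidefinite.
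\end{enumerate}
\end{theorem}

\subsection{One walker}

A state of a block with one walker and a word $w$ of length $T$ has the form
\begin{equation}\label{eq:onewalker}
  \sum_{t=0}^T\ket{w_0\cdots w_{t-1}}\ox\psi_t\ox\ket{w_t\cdots w_{T-1}},
  \qquad\psi_t\in W,
\end{equation}
and its squared norm is $\|\psi\|^2=\sum_t\|\psi_t\|^2$. For a subspace
$U\subseteq W$ consider the quadratic form
\[
  E_{w,U}(\psi)=
  \underbrace{\|\psi_0-\Pi_U\psi_0\|^2
    +\sum_{t=0}^{T-1}\|\psi_{t+1}-M_{w_t}\psi_t\|^2}_{R(\psi)}
  +|f\psi_T|^2-\tfrac18|g\psi_T|^2 .
\]
If the block is closed, the quadratic form of its operator on the
states~\eqref{eq:onewalker} is $E_{w,\C v}$.

\begin{lemma}[Cheating does not pay]\label{lem:walker}\leavevmode
\begin{enumerate}
\item\label{it:positive} If $|fM_w\varphi|\ge|gM_w\varphi|$ for all $\varphi\in U$,
  then $E_{w,U}\ge0$.
\item\label{it:negative} If $w$ is accepted, then $E_{w,\C v}$ has exactly one negative
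  eigenvalue. It lies in $[-\kappa_w/4,-\kappa_w/12]$, where
  $\kappa_w=|gM_w\hat v|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\varphi=\Pi_U\psi_0$ and $\eta=\psi_T-M_w\varphi$. Let
$\epsilon_0=\psi_0-\varphi$ and $\epsilon_{t+1}=\psi_{t+1}-M_{w_t}\psi_t$, so that
$R=\sum_t\|\epsilon_t\|^2$. Then
$\eta=\sum_{t=0}^TM_{w_{T-1}}\cdots M_{w_t}\epsilon_t$, where the product is empty for
$t=T$. Since $\|M_b\|\le\frac12$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:error}
  \|\eta\|^2\le\Bigl(\sum_{t=0}^T2^{-(T-t)}\|\epsilon_t\|\Bigr)^2\le\tfrac43R .
\end{equation}

(\ref{it:positive}) Using $\|f\|,\|g\|\le1$ and the hypothesis,
\[
  |g\psi_T|\le|gM_w\varphi|+\|\eta\|\le|fM_w\varphi|+\|\eta\|\le|f\psi_T|+2\|\eta\| .
\]
By~\eqref{eq:error} and Cauchy--Schwarz,
$|g\psi_T|^2\le(1+\frac{16}3)(|f\psi_T|^2+R)$. As $1+\frac{16}3<8$, we obtain
$E_{w,U}\ge0$.

(\ref{it:negative}) The form is a positive semidefinite form minus a form of rank one,
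so it has at most one negative eigenvalue. By~\eqref{eq:error},
\[
  \tfrac18|g\psi_T|^2\le\tfrac14|gM_w\varphi|^2+\tfrac14\|\eta\|^2
  \le\tfrac14\kappa_w\|\psi\|^2+\tfrac13R ,
\]
which gives the lower bound. For the upper bound take $\psi_0=\hat v$ and
$\psi_{t+1}=M_{w_t}\psi_t$. Then $R=0$ and $\|\psi\|^2\le\frac43$. By
Theorem~\ref{thm:matrices}(\ref{it:test}), the form takes a value of at most
$(\frac1{100}-\frac18)\kappa_w$. The Rayleigh quotient is therefore at most
$-\frac{69}{800}\kappa_w<-\kappa_w/12$.
\end{proof}

\subsection{Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:blocks}]
The operator of a block that is not closed is a sum of positive semidefinite terms.
For a closed block we distinguish three cases.

\medskip\noindent\emph{Case 1: no walker.} The operator is zero.

\medskip\noindent\emph{Case 2: at least two walkers.} The quadratic form of a hopping
term is a sum of squares $\|\psi'-M_b\psi\|^2$, one for each letter $b$ and each basis
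configuration of the other sites. Each square describes the hop of one particular
walker. Discard the squares that belong to walkers other than the rightmost. Discard
also the start penalty, and all pair penalties except the one between the two
rightmost walkers. This can only lower the form.

What remains moves only the rightmost walker. It splits into a direct sum, indexed by
the basis configuration of the sites up to and including the previous walker, and by
the word $w$ to the right of that walker. The pair penalty acts when the rightmost
walker stands before all letters of $w$, and equals
$|\langle e_2,\psi_0\rangle|^2=\|\psi_0-\Pi_V\psi_0\|^2$. So each summand is
$E_{w,V}$. By Theorem~\ref{thm:matrices}(\ref{it:V}), $gM_w$ vanishes on $V$, and
Lemma~\ref{lem:walker}(\ref{it:positive}) shows that each summand is non-negative.

\medskip\noindent\emph{Case 3: one walker.} If the word is not accepted, the operator
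is positive semidefinite by Theorem~\ref{thm:matrices}(\ref{it:test}) and
Lemma~\ref{lem:walker}(\ref{it:positive}). This settles the non-halting case, and the
case of blocks shorter than $\ell-1$.

If UTM halts, let $-\delta$ be the negative eigenvalue for the word $w^*$. By
Lemma~\ref{lem:walker}(\ref{it:negative}) it is simple, and
$\kappa_{w^*}/12\le\delta\le\kappa_{w^*}/4\le1/256$. Any other accepted word has
$\kappa_w\le\kappa_{w^*}/36^2$ by Theorem~\ref{thm:matrices}(\ref{it:halt}). Its
negative eigenvalue is therefore at least $-3\delta/36^2>-\delta/2$.
\end{proof}

\section{Putting it all together}\label{sec:together}

\subsection{Undecidability of the ground state energy density}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We claim that
\begin{equation}\label{eq:energy}
  \lambda_0(H_0^L)=
  \begin{cases}
    0&\text{if UTM does not halt on }n,\\
    -\delta\lfloor L/\ell\rfloor&\text{if it halts.}
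  \end{cases}
\end{equation}
In the first case $H_0^L\ge0$ by Theorem~\ref{thm:blocks}, and $\ket\#^{\ox L}$ has
energy zero. In the second, a block of negative energy occupies at least $\ell$ sites
together with its closing marker, and contributes at least $-\delta$. The resulting
bound is attained by $\lfloor L/\ell\rfloor$ copies of $\Omega\ox\ket\#$ followed by
markers. Dividing the interaction~\eqref{eq:H0} by $5$ gives the theorem.
\end{proof}

\subsection{The spectral gap with six levels}\label{sec:six}

All our gapless spectra come from the one-magnon band of a ferromagnet. If $U$ has an
orthonormal basis $\varphi,\varphi'$, then
\begin{equation}\label{eq:exchange}
  A_U(\varphi\ox\varphi)=0,\qquad
  A_U(\varphi'\ox\varphi)=-A_U(\varphi\ox\varphi')
  =\tfrac12(\varphi'\ox\varphi-\varphi\ox\varphi').
\end{equation}
So a single $\varphi'$ in a background of $\varphi$'s moves as in the following
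standard lemma.

\begin{lemma}[Spin waves]\label{lem:waves}
Let $H$ be Hermitian, $\beta>0$ and $J\ge2$. Suppose that $\xi_0,\dots,\xi_{J+1}$ are
orthonormal vectors with
\[
  (H-\lambda)\xi_j=\beta\bigl(\xi_j-\tfrac12\xi_{j-1}-\tfrac12\xi_{j+1}\bigr),
  \qquad1\le j\le J .
\]
Then every point of $[\lambda,\lambda+2\beta]$ is within $\beta/\sqrt J$ of the
spectrum of $H$.
\end{lemma}

\begin{proof}
For real $q$ let $\xi=\sum_{j=1}^Je^{iqj}\xi_j$, which has norm $\sqrt J$. The vector
$(H-\lambda-\beta(1-\cos q))\xi$ has components only along $\xi_0$, $\xi_1$, $\xi_J$
and $\xi_{J+1}$, each of modulus $\beta/2$. Its norm is therefore $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take
\begin{equation}\label{eq:main}
  h=h_0+\proj\#\ox(\id-\proj\#)+A_V,\qquad h_1=S .
\end{equation}
Dividing both terms by $7$ at the end makes the strength at most $1$. The second term
of $h$ adds $1$ to the energy of every block that is preceded by a marker. Let $H'$
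denote $H^L$ with the terms $A_V$ left out.

\medskip\noindent\emph{Halting case.} Let $L\ge\ell$ and fix the marker positions. If
$j\ge1$ blocks are preceded by a marker, then $H'\ge j-(j+1)\delta>0$ in this sector.
In every other sector there is at most one block, and it starts at the first site. By
Theorem~\ref{thm:blocks}, $H'$ therefore has the simple eigenvalue $-\delta$, with
eigenvector
\[
  \Omega\ox\ket\#^{\ox(L-\ell+1)},
\]
and all its other eigenvalues are at least $-\delta/2$. The terms $A_V$ are positive
semidefinite, and they annihilate this vector because it contains only one walker.
Hence it is the unique ground state of $H^L$, and $\lambda_1-\lambda_0\ge\delta/2$.

\medskip\noindent\emph{Non-halting case.} Now $H^L\ge H_0^L\ge0$, and
$\ket\#^{\ox L}$ has energy zero, so $\lambda_0=0$. Let $\varphi$ be the unit vector
in the direction of $\Pi_Vv$, and complete it to an orthonormal basis
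$\varphi,\varphi'$ of $V$. Consider the states with $\hat v$ on the first site,
$\varphi'$ on one of the sites $2,\dots,L$, and $\varphi$ on all the others.

These states contain no letters or markers, their first site is annihilated by $S$,
and all later sites lie in $V$. So $H'$ annihilates them. Moreover
$A_V(\hat v\ox\varphi)=A_V(\Pi_V\hat v\ox\varphi)=0$. By~\eqref{eq:exchange}, they
satisfy the hypothesis of Lemma~\ref{lem:waves} with $\lambda=0$, $\beta=1$ and
$J=L-3$. The family is therefore gapless.

\medskip\noindent\emph{Square lattice.} With $\hcol=0$ the Hamiltonian is a sum of $L$
independent chains. Its gap equals that of one chain, and every excitation energy of
one chain is an excitation energy of the whole system.
\end{proof}

To obtain any larger $d$, add further states that behave like $\ket\#$
in~\eqref{eq:main} and carry an on-site penalty $1$. Their positions are conserved,
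and the spectrum of the chain below $\lambda_0+1$ is unchanged.

\subsection{A uniform gap}

We now add a vacuum state $\ket\emptyset$ to each site. We call the other states
\emph{active}, and write $\Pi=\id-\proj\emptyset$. The classical interaction
$I_{\mathrm{cl}}$ consists of $\Pi-\frac12\id$ on sites and
$\frac12\id-\Pi\ox\Pi$ on horizontal bonds, and has strength $\frac12$. On a row of
$L$ sites its energy is $-\frac12$ plus the number of \emph{active intervals}, meaning
maximal intervals of active sites.

\begin{proof}[Proof of Theorem~\ref{thm:uniform} for the chain]
Let $\C^{13}=(\C^6\ox\C^2)\oplus\spn(\ket\emptyset)$. Let $I(n)$ have on-site term
$S\ox\id$ and two-site term $h_0\ox\id+\id\ox A_{\C^2}$, both acting on active sites.
Its strength is at most $21/4$, which gives~(i).

The positions of the vacuum states are conserved. Once they are fixed,
\[
  H^L=-\tfrac12+\sum_{X}\Bigl(1+\beta H_0^X\ox\id
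      +\beta\,\id\ox\sum_{\{i,i+1\}\subseteq X}A_{\C^2}^{(i,i+1)}\Bigr),
\]
where $X$ runs over the active intervals and $H_0^X$ is the
Hamiltonian~\eqref{eq:H0} on $X$. In the non-halting case every summand is at least
$1$. So $\ket\emptyset^{\ox L}$ is the unique ground state, and the gap is at least
$1$.

In the halting case, \eqref{eq:energy} shows that every sector with an active site has
energy at least $\frac12-\beta\delta\lfloor L/\ell\rfloor$. For large $L$ this is
below the vacuum energy $-\frac12$. It is attained with all sites active, by a ground
state of $H_0^L$ and aligned qubits. Flipping one qubit and applying
Lemma~\ref{lem:waves} with $J=L-2$ shows that the family is gapless.
\end{proof}

On the square lattice we can do without the extra qubit. We force each active row to
end in a walker whose state in $V$ is free, and couple these walkers vertically.

\begin{proof}[Proof of Theorem~\ref{thm:uniform} for the square lattice]
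Let $\C^7=\C^6\oplus\spn(\ket\emptyset)$ and $Y=\Pi-\Pi_V$. Define
\begin{align*}
  h_1&=\Pi-\tfrac12\id+\beta\,(S+Y),\\
  \hrow&=\tfrac12\id-\Pi\ox\Pi+\beta\,(h_0-Y\ox\Pi),\\
  \hcol&=\beta A_W .
\end{align*}
The coefficients of $\beta$ have norm at most $21/4$, which gives~(i). With the vacuum
positions fixed, the on-site and horizontal terms of one row add up to
\begin{equation}\label{eq:row}
  -\tfrac12+\sum_X\bigl(1+\beta B_{|X|}\bigr),\qquad B_l=H_0^l+Y^{(l)} .
\end{equation}
Here $X$ runs over the active intervals of the row, and $B_{|X|}$ acts on $X$.

\medskip\noindent\emph{Non-halting case.} We have $B_l\ge0$ and $\hcol\ge0$. So
$H^L+L/2$ annihilates the state with $\ket\emptyset$ on every site, and is at least
$1$ on its orthogonal complement. This proves~(ii).

\medskip\noindent\emph{Halting case: lower bound.} Clearly $B_1\ge0$. We claim that
\begin{equation}\label{eq:B}
  B_l\ge-\delta\lfloor(l-2)/\ell\rfloor\qquad(l\ge2).
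\end{equation}
Fix the marker positions. If neither of the last two sites is a marker, all closed
blocks and their closing markers lie within the first $l-2$ sites. Then~\eqref{eq:B}
follows from Theorem~\ref{thm:blocks}.

Otherwise the last site is a marker or a block of length one. Its contribution is the
operator $S+Y$. This equals $1$ on markers and letters, and equals
$\id-\proj{\hat v}+\proj{e_2}$ on $W$. Since
$|\langle e_2,\hat v\rangle|\ge\frac12$, the smallest eigenvalue on $W$ is
\[
  1-\sqrt{1-|\langle e_2,\hat v\rangle|^2}\ \ge\ 1-\tfrac{\sqrt3}2\ >\ \delta .
\]
The other blocks contribute at least
$-\delta\lfloor l/\ell\rfloor\ge-\delta\lfloor(l-2)/\ell\rfloor-\delta$. This
proves~\eqref{eq:B}.

Put $j=\lfloor(L-2)/\ell\rfloor$ and $E_L=\frac12-\beta\delta j$, and take $L$ so large
that $E_L<-\frac12$. By~\eqref{eq:row} and~\eqref{eq:B}, every row has energy at least
$E_L$. Hence $H^L\ge LE_L$.

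\medskip\noindent\emph{Halting case: the band.} On $L-1$ sites consider
\[
  \Psi=(\Omega\ox\ket\#)^{\ox j}\ox\ket\#^{\ox(L-2-j\ell)}\ox\hat v .
\]
For any $\varphi\in V$, the last block of $\Psi\ox\varphi$ is $\hat v\ox\varphi$. It is
annihilated by the start, hopping and pair terms and by $Y^{(L)}$. So $\Psi\ox\varphi$
is an eigenvector of the row operator~\eqref{eq:row} with eigenvalue $E_L$.

Let $i<L$. Because $\Omega$ has the form~\eqref{eq:onewalker}, the vector
$\Pi_W^{(i)}\Psi$ is the product of a vector in $W$ at site $i$ and a vector on the
remaining sites. If two adjacent rows are both in the state $\Psi$, their component
with two walkers in column $i$ is therefore symmetric in those two sites. It is
annihilated by $A_W$.

Now take the subspace in which the first $L-1$ sites of every row are in the state
$\Psi$ and the last column is in $V^{\ox L}$. We have shown that it is invariant, and
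that $H^L$ acts on it as
\[
  LE_L+\beta\sum_{i=1}^{L-1}A_V^{(i,i+1)},
\]
where the sum runs along the last column. Aligned spins have energy $LE_L$, so this is
$\lambda_0$. By~\eqref{eq:exchange} and Lemma~\ref{lem:waves}, every point of
$[\lambda_0,\lambda_0+2\beta]$ is within $\beta/\sqrt{L-2}$ of the spectrum. This
proves~(iii).
\end{proof}

\end{document}
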